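\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Primitive divisors of $\al^{n}-\be^{n}$ in fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ga$ be a non-zero algebraic number of degree $d$ which is not a root of unity. We prove that $\ga^{n}-1$ has a primitive divisor for all $n>C(\eps)d^{20/7+\eps}$. If the height of $\ga$ is at least $1$, or if $\bbQ(\ga)$ is a Galois extension of $\bbQ$, the exponent $20/7$ can be replaced by $2$. The bounds of Stewart, Voutier, and Bilu and Luca are exponential in $d$. The main step shows that many conjugates of $\ga$ cannot all be very close to primitive $n$-th roots of unity.
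\end{abstract}

\maketitle

\section{Introduction}

Let $\ga$ be a non-zero algebraic number of degree $d$ which is not a root of unity, and let $h(\ga)$ be its absolute logarithmic height. A prime ideal $\cP$ of $\bbQ(\ga)$ is a {\it primitive divisor} of $\ga^{n}-1$ if $\ga$ is a unit at $\cP$ and has order exactly $n$ modulo $\cP$. If $\ga=\be/\al$ with $\al$ and $\be$ coprime algebraic integers, then any prime ideal of $\bbQ(\al,\be)$ above $\cP$ divides $\al^{n}-\be^{n}$ and divides no $\al^{m}-\be^{m}$ with $1\le m<n$. The pairs $(\al,\be)$ which generate Lucas and Lehmer sequences have $d\le2$, and for $n>2$ one recovers the usual notion of primitive divisor for these sequences.

Voutier \cite[Theorem~1]{Vout} proved that the $n$-th element of a Lucas or Lehmer sequence with $h(\be/\al)\le4$ has a primitive divisor for $n>30$. Bilu, Hanrot and Voutier \cite{BHV} removed the condition on the height, and the number $30$ cannot be lowered. The question left open is what takes its place when $d$ is arbitrary.

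Schinzel \cite{Sch} showed that there is a bound depending only on $d$. For $\ga=\be/\al$ as above, Stewart \cite{Ste} obtained the bound $\max\{2(2^{d}-1),e^{452}d^{67}\}$, and Voutier \cite[Theorem~2]{Vout} improved it to
\[
\max\left\{2(2^{d}-1),\,4000(d\log(3d))^{12}\right\}.
\]
Bilu and Luca \cite[Theorem~4.2]{BL} proved that $\max\{2^{d+1},10^{30}d^{9}\}$ will do for every $\ga$. Our main result is the following.

\begin{theorem}
\label{thm:one}
For each $\eps>0$ there is an effectively computable number $C(\eps)$ with the following property. If $\ga$ is a non-zero algebraic number of degree $d$ which is not a root of unity, then $\ga^{n}-1$ has a primitive divisor for all
\[
n>C(\eps)\,d^{20/7+\eps}.
\]
\end{theorem}

As in \cite{Sch} and \cite{Ste}, we estimate the norm of $\Phi_{n}(\ga)$, where $\Phi_{n}$ is the $n$-th cyclotomic polynomial. The exponential term in the earlier bounds comes from the primes dividing $n$, and we remove it with a resultant of the kind used by Dobrowolski \cite{Dob}. If one then applies the estimate of Laurent, Mignotte and Nesterenko \cite{LMN} for linear forms in two logarithms to each conjugate of $\ga$, one obtains the exponent $3+\eps$.

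Most of our work goes into passing below $3$, and for this the conjugates have to be treated together. If there is no primitive divisor and $n$ is much larger than $d^{2}$, then many conjugates of $\ga$ are very close to roots of unity. Following an idea which goes back to Wirsing \cite{Wir}, we form tuples of these conjugates. We construct a polynomial of small height which vanishes at the tuples and at some of their powers, and show that it also vanishes on the Galois orbits of the nearby torsion points. By the theorems of Beukers and Smyth \cite{BS}, Amoroso and Viada \cite{AV} and Mart\'{\i}nez \cite{Mar}, many of these points lie on torsion cosets of positive dimension and small degree. The relations which define the cosets then lead to a contradiction.

Theorem~\ref{thm:one} uses quadruples of conjugates. Pairs give a stronger result unless the height is small, and we treat them first because they are also needed for Theorem~\ref{thm:one}.

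\begin{theorem}
\label{thm:two}
For each $\eps>0$ there is an effectively computable number $C(\eps)$ such that, for every $\ga$ as in Theorem~\ref{thm:one}, $\ga^{n}-1$ has a primitive divisor for all
\[
n>C(\eps)\left(\frac{d}{\min\{1,h(\ga)\}}\right)^{2+\eps}.
\]
\end{theorem}

When $\bbQ(\ga)/\bbQ$ is Galois, Amoroso and Masser \cite{AM} have shown that $h(\ga)\ge c(\eps)d^{-\eps}$. So Theorem~\ref{thm:two} gives the exponent $2+\eps$ for all such $\ga$.

The exponent cannot be smaller than $1$. For $n\ge2$, a root $\ga$ of $2\Phi_{n}(X)-1$ is neither zero nor a root of unity, its degree is at most $\varphi(n)$, and $\ga^{n}-1$ has no primitive divisor. We expect that $1+\eps$ is the true exponent. We have not been able to prove this, nor to reach $2+\eps$ for all numbers of small height.

\section{Preliminary Lemmas to Theorem~\ref{thm:two}}

Let $\ga_{1},\ldots,\ga_{d}$ be the conjugates of $\ga$ and let $a>0$ be the leading coefficient of its minimal polynomial over $\bbZ$. We put
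\[
h=h(\ga),\qquad \ell=dh=\log a+\sum_{i=1}^{d}\log^{+}|\ga_{i}|.
\]
We write $\tau(n)$ for the number of divisors of $n$, and $|\la|$ for the maximum norm of a vector $\la$. The constants implied by $O$ and $\ll$ are absolute and effectively computable.

\begin{lemma}
\label{lem:known}
{\rm (i)} We have $\ell\gg(\log(3d))^{-3}$.

\noindent
{\rm (ii)} For every integer $N\ge2$,
\[
\log|\ga^{N}-1|\ge-82(d\log(3d))^{3}h(\log N)^{2}.
\]
\end{lemma}

\begin{proof}
If $d=1$, then $h\ge\log2$ and $|\ga^{N}-1|\ge e^{-h}$. For $d\ge2$, part (i) follows from Dobrowolski's theorem \cite{Dob}, and part (ii) is Lemma~3(ii) of \cite{Vout}, which is deduced from \cite{LMN}.
\end{proof}

\begin{lemma}
\label{lem:arch}
Let $n\ge3$, let $z$ be a complex number with $\Phi_{n}(z)\ne0$, and put $V(z)=\max_{\xi}\log^{+}(1/|z-\xi|)$, where $\xi$ runs over the primitive $n$-th roots of unity. Then
\[
\log|\Phi_{n}(z)|\ge\varphi(n)\log^{+}|z|-V(z)-O(\tau(n)\log n).
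\]
\end{lemma}

\begin{proof}
If $|z|>1$, then $|\Phi_{n}(z)|=|z|^{\varphi(n)}|\Phi_{n}(1/\bar z)|$ and $V(1/\bar z)\le V(z)+\log2$. So we may assume that $|z|\le1$ and, by continuity, that $z^{n}\ne1$.

For $g\mid n$, let $r_{g}$ be the distance from $z$ to the nearest $g$-th root of unity. Then
\[
r_{g}/5\le|z^{g}-1|\le gr_{g}.
\]
For the lower bound, rotate $z$ so that $|\arg z|\le\pi/g$, and note that $1-|z|$ and $|\arg z|/\pi$ are both at most $|z^{g}-1|$.

Let $\xi$ be an $n$-th root of unity nearest to $z$, and let $e$ be its order. If $e\mid g$ then $r_{g}=|z-\xi|$, and otherwise $2/n\le r_{g}\le2$. Since $\Phi_{n}(z)=\prod_{g\mid n}(z^{g}-1)^{\mu(n/g)}$, we obtain
\[
\log|\Phi_{n}(z)|=\log|z-\xi|\sum_{e\mid g\mid n}\mu(n/g)+O(\tau(n)\log n).
\]
The sum is $1$ if $e=n$ and $0$ otherwise.
\end{proof}

The next lemma replaces Lemma~4 of \cite{Sch}, which requires $n>2(2^{d}-1)$.

\begin{lemma}
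\label{lem:padic}
For each prime $p$ dividing $n$,
\[
\sum_{\cP\mid p}\max\{0,\ord_{\cP}\Phi_{n}(\ga)\}\log N\cP\le2d\log n+d^{2}+6d^{2}\ell.
\]
\end{lemma}

\begin{proof}
In this proof we take the $\ga_{i}$ in $\overline{\bbQ}_{p}$, with the valuation $v$ for which $v(p)=1$. The left-hand side is $(\log p)\sum_{i}\max\{0,v(\Phi_{n}(\ga_{i}))\}$.

Fix $i$, and let $\zeta$ be a primitive $n$-th root of unity for which $W_{i}=v(\ga_{i}-\zeta)$ is largest. For any other primitive $n$-th root $\zeta'$ we have $v(\ga_{i}-\zeta')\le v(\zeta-\zeta')$. Hence
\[
v(\Phi_{n}(\ga_{i}))\le W_{i}+v(\Phi_{n}'(\zeta))\le W_{i}+v(n).
\]
Put $I=\{i:W_{i}>1\}$. It is enough to show that $(\log p)\sum_{i\in I}W_{i}\le d^{2}+6d^{2}\ell$, and we may assume that $I$ is not empty.

Let $q$ be the largest power of $p$ dividing $n$, and let $i\in I$. There are $\varphi(q)$ primitive $n$-th roots of unity $\zeta'$ with $\zeta'^{\,q}=\zeta^{pq}$, and they are all conjugate to $\zeta$ over $\bbQ_{p}$. So for each of them there is a $j$ with $v(\ga_{j}-\zeta')=W_{i}$. These $j$ are distinct, because the difference of two distinct roots of unity has valuation at most $1$. It follows that $p-1\le\varphi(q)\le d$, and that $v(\ga_{j}^{q}-\ga_{i}^{pq})\ge W_{i}$ for at least $\varphi(q)$ values of $j$.

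Now consider the rational integer
\[
R=a^{dq(p+1)}\prod_{i,j=1}^{d}\left(\ga_{j}^{q}-\ga_{i}^{pq}\right).
\]
It is not zero, since $\ga_{j}^{q}$ and $\ga_{i}^{pq}$ have different heights. By Gauss's lemma, $v(a)+\sum_{i}\min\{0,v(\ga_{i})\}=0$. Therefore
\[
\varphi(q)(\log p)\sum_{i\in I}W_{i}\le v(R)\log p\le\log|R|\le d^{2}\log2+dq(p+1)\ell.
\]
As $q\le2\varphi(q)$ and $p+1\le3d$, the lemma follows.
\end{proof}

The additive term $\log2$ in Liouville's inequality is too large for numbers of small height. We use instead a weighted form of Mahler's inequality for the discriminant \cite{Mah}. Energy estimates of this kind are familiar from equidistribution theory; see \cite{FRL}.

\begin{lemma}
\label{lem:energy}
Let $w$ be a Galois-invariant probability measure on a finite set of algebraic numbers of height at most $H$, and suppose that no point has mass greater than $\eta$. Let $n\ge2$ and $U\ge2\log n$, and let $\kappa$ be the $w\times w$ measure of the set of pairs $(x,y)$ with $0<|x-y|\le e^{-U}$. Then
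\[
\kappa U\le4H+2\eta\log n+4/n.
\]
\end{lemma}

\begin{proof}
Put $D(x,y)=|x-y|/(\max\{1,|x|\}\max\{1,|y|\})$. The same expression is at most $1$ at each finite place. So the product formula and the invariance of $w$ give
\begin{equation}
\label{eq:product}
\sum_{x\ne y}w(x)w(y)\log D(x,y)\ge-2H.
\end{equation}

Let $x^{*}=x$ if $|x|\le1$, and $x^{*}=1/\bar x$ otherwise. Put $\rho=1-1/n$ and $K(x,y)=\log|1-\rho x^{*}\overline{y^{*}}|$. We have $D(x,y)\le|1-x^{*}\overline{y^{*}}|$, and $\rho|1-u|\le|1-\rho u|$ for $|u|\le1$. Hence
\[
\log D(x,y)\le K(x,y)+2/n.
\]
Also $K(x,y)\ge-\log n$ and
\[
\sum_{x,y}w(x)w(y)K(x,y)=-\sum_{l\ge1}\frac{\rho^{l}}{l}\Bigl|\sum_{x}w(x)(x^{*})^{l}\Bigr|^{2}\le0.
\]
The diagonal has measure at most $\eta$. So the pairs with $|x-y|>e^{-U}$ contribute at most $(\eta+\kappa)\log n+2/n$ to the sum in (\ref{eq:product}). The other pairs contribute at most $-\kappa U$, and the lemma follows.
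\end{proof}

\begin{lemma}
\label{lem:siegel}
Suppose we are given a Galois-stable set of $R\le N/2$ non-zero vectors in $\overline{\bbQ}^{N}$, each of projective logarithmic height at most $H$. Then there is a non-zero $x\in\bbZ^{N}$, orthogonal to all of them, with
\[
\log|x|\le2RH/N+\log N.
\]
\end{lemma}

\begin{proof}
The vectors span a subspace defined over $\bbQ$, of some dimension $R'\le R$. By Hadamard's inequality, its logarithmic height is at most $R'(H+\frac12\log N)$. The Siegel lemma of Bombieri and Vaaler \cite{BV} provides an $x$ for which $\log|x|$ is at most this height divided by $N-R'$.
\end{proof}

A {\it torsion coset} in $\Gm^{m}$ is a set $B=\omega T$, where $T=T_{B}$ is a subtorus and $\omega$ is a torsion point. Let $q_{B}$ be the order of $\omega$ modulo $T$, so that $B$ has $\varphi(q_{B})$ conjugates over $\bbQ$. The lattice
\[
\Lambda_{B}=\{\la\in\bbZ^{m}:x^{\la}=1\text{ for all }x\in B\}
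\]
is the same for all these conjugates. It has rank $m-\dim B$, and it has index $q_{B}$ in $\Lambda_{T}$. Let $\Delta(B)$ be the largest absolute value of a maximal minor of a basis of $\Lambda_{B}$. Then $\Delta(B)=q_{B}\Delta(T_{B})$.

\begin{lemma}
\label{lem:cosets}
Let $m\in\{2,4\}$, and let $P\in\bbZ[X_{1},\ldots,X_{m}]$ be non-zero and of degree less than $L$ in each variable. There is a finite family of torsion cosets of dimension less than $m$ such that every torsion zero of $P$ lies on a conjugate of one of them and, for each $j$,
\[
\sum_{\dim B=j}\varphi(q_{B})\Delta(T_{B})\ll L^{m-j}.
\]
\end{lemma}

\begin{proof}
Mart\'{\i}nez \cite{Mar} proved that, in a subvariety of $\Gm^{m}$ defined by polynomials of degree at most $D$, the degrees of the maximal torsion cosets of dimension $j$ have sum at most $c_{m}D^{m-j}$, with $c_{m}$ explicit. Apply this to the hypersurface $P=0$ and take one coset from each Galois orbit.

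It remains to see that $\Delta(T)\le\deg T$. A non-zero maximal minor of $\Lambda_{T}$, formed with a set $J$ of columns, is up to sign the number of points of $T$ with $x_{l}=1$ for all $l\notin J$. This number is at most $\deg T$ by B\'ezout's theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:two}}

Fix $0<\eps<1$. Throughout the rest of the paper we assume that $n$ exceeds an effectively computable function of $\eps$, that
\begin{equation}
\label{eq:standing}
d^{2}\le n^{1-\eps},
\end{equation}
and that $\ga^{n}-1$ has no primitive divisor. Since $\eps$ is arbitrary, it is enough to reach a contradiction under the further assumption $(d/\min\{1,h\})^{2}\le n^{1-\eps}$ for Theorem~\ref{thm:two}, and $d^{20/7}\le n^{1-\eps}$ for Theorem~\ref{thm:one}. Each of these implies (\ref{eq:standing}).

\medskip

\noindent
{\bf Notations.} Put $E=n^{\eps/c_{0}}$, where $c_{0}$ is a large absolute constant. We write $A\lesssim B$ if $A\le E^{c}B$ for an absolute constant $c$ which does not depend on $c_{0}$. Absolute constants, $\log n$, $\tau(n)$, $n/\varphi(n)$ and, by Lemma~\ref{lem:known}(i), $1/\ell$ are all $\lesssim1$. We call a quantity {\it negligible} if it is $\lesssim n^{-\eps/100}$. Only finitely many constants $c$ occur. We fix $c_{0}$ so large that each negligible quantity below stays less than $1$ when multiplied by any of the powers of $E$ which occur. In particular, no quantity is both negligible and $\gtrsim1$.

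\subsection{Conjugates near roots of unity}

The numerator of the ideal $(\Phi_{n}(\ga))$ has norm $a^{\varphi(n)}\prod_{i}|\Phi_{n}(\ga_{i})|$. A prime ideal which divides this numerator but not $n$ is a primitive divisor, so there is no such prime ideal. Lemmas~\ref{lem:arch} and \ref{lem:padic} therefore give
\[
\varphi(n)\ell-\sum_{i=1}^{d}V(\ga_{i})\lesssim d^{2}\ell.
\]
By (\ref{eq:standing}), $\sum_{i}V(\ga_{i})\ge\varphi(n)\ell/2$. Number the conjugates so that $V(\ga_{i})$ is non-increasing. Then, for some $k\le d$,
\[
kV(\ga_{k})\ge\frac{\varphi(n)\ell}{2(1+\log d)}\ge\frac{n\ell}{E}.
\]
Put $\cG=\{1,\ldots,k\}$. For each $i\in\cG$ there is a primitive $n$-th root of unity $\xi_{i}$ with
\begin{equation}
\label{eq:close}
|\ga_{i}-\xi_{i}|\le e^{-V},\qquad\text{where}\quad V=\frac{n\ell}{kE}\ge n^{1/3}.
\end{equation}

For $\bi=(i_{1},\ldots,i_{r})$ we put $\ga_{\bi}=(\ga_{i_{1}},\ldots,\ga_{i_{r}})$, and we define $\xi_{\bi}$ in the same way. For an integer $c$, the point $\ga_{\bi}^{c}$ is formed coordinatewise. For a vector $\la\in\bbZ^{r}$, the number $\ga_{\bi}^{\la}$ is $\prod_{l}\ga_{i_{l}}^{\la_{l}}$. We call $\bi$ {\it independent} if $\ga_{\bi}^{\la}\ne1$ for all $\la\ne0$.

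\begin{lemma}
\label{lem:relations}
Let $2\le r\le4$ and $0\ne\la\in\bbZ^{r}$. The number $\nu(\la)$ of $\bi\in\cG^{r}$ with $\xi_{\bi}^{\la}=1$ and $\ga_{\bi}^{\la}\ne1$ satisfies
\[
\nu(\la)\lesssim d^{r-1}k|\la|/n.
\]
\end{lemma}

\begin{proof}
This is trivial if $|\la|\ge n$. If $|\la|<n$ and $\nu(\la)>0$, then $\la$ has at least two non-zero entries, say $\la_{1}$ and $\la_{2}$. Choose $\bi$ uniformly at random in $\{1,\ldots,d\}^{r}$, and put
\[
X=\ga_{i_{1}}^{\la_{1}},\qquad Y=\prod_{l\ge2}\ga_{i_{l}}^{-\la_{l}}.
\]
These variables are independent, their laws are Galois-invariant, and their values have height at most $3|\la|h$. Neither takes any value with probability greater than $|\la|/d$.

If $\bi$ is counted by $\nu(\la)$, then $0<|X-Y|\le e^{-V/2}$ by (\ref{eq:close}). Apply Lemma~\ref{lem:energy} to the average of the two laws, with $U=V/2$. We have $\kappa\ge\nu(\la)/(4d^{r})$, and so
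\[
\nu(\la)V\ll d^{r-1}|\la|(\ell+\log n)\lesssim d^{r-1}|\la|\ell. \qedhere
\]
\end{proof}

Let $s$ be the number of $j$ for which $\ga_{j}/\ga_{i}$ is a root of unity, and let $s_{g}\le s$ be the number of $j$ with $\ga_{j}^{g}=\ga_{i}^{g}$. Neither number depends on $i$.

We now thin out $\cG$. For each $g\mid n$, remove every $i$ for which more than $2\tau(n)\nu(g,-g)/k$ indices $j\in\cG$ satisfy $\xi_{j}^{g}=\xi_{i}^{g}$ and $\ga_{j}^{g}\ne\ga_{i}^{g}$. At most $k/2$ indices are removed in all. From now on $\cG$ denotes the set which remains, so $k/2\le|\cG|\le k$.

For $g\ge1$, let $\psi(g)$ be the largest size of a fibre of the map $i\mapsto\xi_{i}^{g}$ on $\cG$. By Lemma~\ref{lem:relations},
\begin{equation}
\label{eq:fibre}
\psi(g)-s_{g}\lesssim dg/n\qquad\text{for }g\mid n.
\end{equation}
In particular $\psi(1)=1$. Since $\psi(g)=\psi(\gcd(g,n))$, it follows that
\begin{equation}
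\label{eq:fibre2}
\psi(g)\le g\quad\text{and}\quad\psi(g)\lesssim s+dg/n\qquad\text{for all }g\ge1.
\end{equation}

Linear forms in logarithms are used only in the next lemma. The product over a class of conjugates in its proof is a device of Rausch \cite{Rau}.

\begin{lemma}
\label{lem:many}
We have $k\gtrsim ns^{2}/d^{2}$.
\end{lemma}

\begin{proof}
Take $i\in\cG$, and let $\ga'$ be the product of the $s$ conjugates $\ga_{j}$ for which $\ga_{j}/\ga_{i}$ is a root of unity. Then $\ga'$ lies in $\bbQ(\ga_{i})$, its degree is at most $d/s$, and its height is $sh$. The root of unity $\ga'/\ga_{i}^{s}$ has degree at most $d$, so its order $g$ is at most $2d^{2}$. By (\ref{eq:close}),
\[
|\ga'^{\,ng}-1|=|\ga_{i}^{sng}-1|\le e^{-V/2}.
\]
Lemma~\ref{lem:known}(ii) for $\ga'$ now gives $V\lesssim(d/s)^{3}sh=d^{2}\ell/s^{2}$.
\end{proof}

\subsection{The auxiliary polynomial}

If $q\mid n$, the coordinates of $\xi_{\bi}^{q}$ are primitive roots of unity of order $n/q$. So the Galois orbit of this point has $\varphi(n/q)$ elements, each determined by any one of its coordinates. In particular, an orbit contains at most $k$ distinct points of the form $\xi_{\bi}^{q}$.

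\begin{lemma}
\label{lem:main}
Let $m\in\{2,4\}$, and let $q$ be a divisor of $n$ with $dq\le ns_{q}$. Let $\Pi\subseteq\cG^{m}$ satisfy $|\Pi|\gtrsim k^{m}$. Suppose that the points $\xi_{\bi}^{q}$ with $\bi\in\Pi$ lie in $\lesssim(k/s_{q})^{m}/t_{0}$ Galois orbits, where $t_{0}>0$. Put $C=1+k/(qt_{0}\ell)$, and suppose that
\[
\theta_{1}=\frac{C^{1+2/m}dq}{n},\qquad
\theta_{2}=\frac{Cd^{m}q}{k^{m-1}n},\qquad
\theta_{3}=\frac{Cd^{m-1}}{k^{m-2}\,t_{0}^{1/m}}\left(\frac{q}{n}\right)^{1-1/m}
\]
are negligible.

Then there are positive integers $t\gtrsim t_{0}$ and $j<m$, a set $\Pi'\subseteq\Pi$ with $|\Pi'|\gtrsim k^{m}$, and a partition of $\Pi'$ into blocks $\Pi_{B}$, indexed by torsion cosets $B$ of dimension $j$ with $q_{B}\mid n$, such that
\begin{itemize}
\item[(a)] if $\bi\in\Pi_{B}$, then $\xi_{\bi}^{q}$ lies on a conjugate of $B$;
\item[(b)] no Galois orbit contains more than $2t$ distinct points $\xi_{\bi}^{q}$ with $\bi\in\Pi'$;
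\item[(c)] every block satisfies $|\Pi_{B}|\gtrsim\Delta(B)\,k^{j}(qt/n)^{1-j/m}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{eq:fibre}), each point $\xi_{\bi}^{q}$ comes from $\lesssim s_{q}^{m}$ tuples $\bi$. Let $\cC$ consist of the first $\lceil E^{c_{1}}C\rceil$ primes not dividing $n$, where the absolute constant $c_{1}$ is chosen below. We have $C\le n$ because $\theta_{1}$ is negligible, so all these primes are $\lesssim C$.

We first select the tuples. Let $c\ne c'$ be in $\cC$. Comparing heights, we see that $\ga_{i}^{qc}\ne\ga_{i'}^{qc'}$ for all $i$ and $i'$. By Lemma~\ref{lem:relations}, there are therefore $\lesssim dkqC/n$ pairs $(i,i')$ with $\xi_{i}^{qc}=\xi_{i'}^{qc'}$. So the number of tuples $\bi$ involved in an equality $\xi_{\bi}^{qc}=\xi_{\bi'}^{qc'}$ with $c\ne c'$ is
\[
\lesssim C^{2}(dkqC/n)^{m}=\theta_{1}^{m}k^{m}.
\]
This is less than $|\Pi|/2$, and we discard these tuples.

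Sort the remaining tuples by the Galois orbit of $\xi_{\bi}^{q}$. There is a power of two, $t\le k$, such that the orbits containing between $t$ and $2t$ distinct points $\xi_{\bi}^{q}$ account for a set $\Pi_{1}$ of $\gg|\Pi|/\log n$ tuples. Each of these orbits accounts for $\lesssim ts_{q}^{m}$ tuples, so our bound for the number of orbits gives $t\gtrsim t_{0}$. The constant here does not depend on $c_{1}$. Since $C\ge k/(qt_{0}\ell)$, we can choose $c_{1}$ so that
\begin{equation}
\label{eq:gain}
G:=\frac{t|\cC|Vq}{n}=\frac{t|\cC|q\ell}{kE}\ge E.
\end{equation}

Next we construct the polynomial. With a second absolute constant $c_{2}$, put
\[
L_{0}=E^{-c_{2}}\frac{k}{s_{q}}\left(\frac{n}{qt}\right)^{1/m},\qquad L=\lfloor L_{0}\rfloor.
\]
The points $\ga_{\bi}^{qc}$, with $\bi\in\{1,\ldots,d\}^{m}$ and $c\in\cC$, form a Galois-stable set of $R=|\cC|(d/s_{q})^{m}$ points. As $t\le k$, we have $R/L_{0}^{m}\lesssim\theta_{2}$. Hence $L\ge L_{0}/2$ and $R\le L^{m}/2$. At each of these points, the vector of the $L^{m}$ monomials of degree less than $L$ in each variable has height at most $mLqch$. Lemma~\ref{lem:siegel} gives a non-zero $P\in\bbZ[X_{1},\ldots,X_{m}]$, of degree less than $L$ in each variable, which vanishes at all $R$ points and whose largest coefficient in absolute value, $|P|$, satisfies
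\[
\log|P|\le A+O(\log n),\qquad A\lesssim C^{2}qd^{m-1}\ell\,s_{q}^{-m}L^{1-m}.
\]
From the definitions of $G$ and $L$,
\begin{equation}
\label{eq:cost}
\frac{A}{G}\lesssim\frac{Ckd^{m-1}}{s_{q}^{m}\,tL^{m-1}}
\lesssim\frac{Cd^{m-1}}{k^{m-2}\,t^{1/m}}\left(\frac{q}{n}\right)^{1-1/m}\lesssim\theta_{3}.
\end{equation}

We claim that $P(\xi_{\bi}^{q})=0$ for all $\bi\in\Pi_{1}$. The orbit of $\xi_{\bi}^{q}$ contains at least $t$ distinct points $\xi_{\bi'}^{q}$ with $\bi'\in\Pi_{1}$. It also contains their $c$-th powers for $c\in\cC$, and these are all distinct by our selection. Since $P(\ga_{\bi'}^{qc})=0$, it follows from (\ref{eq:close}) that $P$ has absolute value at most $n^{O(1)}|P|e^{-V}$ at $t|\cC|$ points of the orbit. At the other points its absolute value is at most $n^{O(1)}|P|$. The product of the values of $P$ over the orbit is thus a rational integer of absolute value at most
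\[
\exp\Bigl(\frac{n}{q}\bigl(A+O(\log n)-G\bigr)\Bigr).
\]
This is less than $1$ by (\ref{eq:gain}) and (\ref{eq:cost}). So one of these conjugate values is zero, and then all of them are.

Finally, apply Lemma~\ref{lem:cosets} to $P$, and assign each $\bi\in\Pi_{1}$ to one coset $B$ of the family which has a conjugate containing $\xi_{\bi}^{q}$. Every coset used has $q_{B}\mid n$. The cosets of dimension $0$ which are used have $q_{B}=n/q$, so there are $\lesssim L^{m}q/n$ of them. The number of tuples assigned to them is
\[
\lesssim L^{m}qts_{q}^{m}/n\le E^{-mc_{2}}k^{m},
\]
with a constant independent of $c_{2}$. We choose $c_{2}$ so that this number is at most $|\Pi_{1}|/2$. Then, for some $j\ge1$, the cosets of dimension $j$ receive $\gtrsim k^{m}$ tuples, and those which are used satisfy
\[
\sum_{B}\Delta(B)\lesssim L^{m-j}\le k^{m-j}\left(\frac{n}{qt}\right)^{1-j/m}.
\]
Discard the blocks for which $|\Pi_{B}|/\Delta(B)$ is less than half of $\sum|\Pi_{B}|/\sum\Delta(B)$. At least half of the tuples remain, and the remaining blocks satisfy (c).
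\end{proof}

\subsection{Pairs of conjugates}

\begin{lemma}
\label{lem:pairs}
Let $q$ be a divisor of $n$ with $dq\le ns_{q}$, and let $\Pi\subseteq\cG^{2}$ be a set of $\gtrsim k^{2}$ independent pairs. Suppose that the points $\xi_{\bi}^{q}$ with $\bi\in\Pi$ lie in $\lesssim(k/s_{q})^{2}/t_{0}$ Galois orbits. Then
\[
\theta=\left(1+\frac{k}{qt_{0}\ell}\right)d\left(\frac{q}{nt_{0}}\right)^{1/2}
\]
cannot be negligible.
\end{lemma}

\begin{proof}
Suppose that it is. An orbit accounts for $\lesssim ks_{q}^{2}$ pairs, so $t_{0}\lesssim k\le d$. With $m=2$, the quantities in Lemma~\ref{lem:main} satisfy
\[
\theta_{1}=\theta^{2}t_{0}/d,\qquad\theta_{2}\le\theta^{2}t_{0}/k,\qquad\theta_{3}=\theta.
\]
So that lemma applies, and $j=1$. Take any block $\Pi_{B}$, and let $\la$ generate $\Lambda_{B}$. Then $|\la|=\Delta(B)$. By (a), (c) and Lemma~\ref{lem:relations},
\[
|\la|k\left(\frac{qt_{0}}{n}\right)^{1/2}\lesssim|\Pi_{B}|\le\nu(q\la)\lesssim\frac{dkq|\la|}{n}.
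\]
This gives $\theta\gtrsim1$, a contradiction.
\end{proof}

We can now prove Theorem~\ref{thm:two}. Assume that $(d/\min\{1,h\})^{2}\le n^{1-\eps}$. Conjugates have equal heights, so a pair $(i,j)$ is independent unless $\ga_{j}/\ga_{i}$ or $\ga_{j}\ga_{i}$ is a root of unity. Thus at most $2sk$ pairs in $\cG^{2}$ are dependent. By Lemma~\ref{lem:many} and (\ref{eq:standing}), $s/k$ is negligible. We may therefore apply Lemma~\ref{lem:pairs} to the set of all independent pairs, with $q=t_{0}=1$. But $k/\ell\le1/h$, and so
\[
\theta\le(1+1/h)\,dn^{-1/2}\le2n^{-\eps/2}
\]
is negligible. This contradiction proves the theorem.

\section{Preliminary Lemmas to Theorem~\ref{thm:one}}

We keep the notation and the standing assumptions of Section~3. First we need to know that most quadruples are independent.

\begin{lemma}
\label{lem:rank}
The number of dependent quadruples in $\cG^{4}$ is $\ll k^{3}sd^{2/3}$.
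\end{lemma}

\begin{proof}
The images of the conjugates of $\ga$ in the $\bbQ$-vector space $\overline{\bbQ}^{\times}\otimes\bbQ$ form a set $\cX$ of $d'=d/s$ non-zero vectors. The Galois group of the normal closure of $\bbQ(\ga)$ acts linearly on the span of $\cX$ and transitively on $\cX$. Let $N_{r}$ be the largest number of elements of $\cX$ in a subspace of dimension at most $r$. We have just seen that $N_{1}\le2$.

Let $r\in\{2,3\}$, suppose that $N_{r}>2N_{r-1}$, and let $U$ be a subspace attaining $N_{r}$. Then $\dim U=r$, and $U$ has at least $(N_{r}/2)^{r}$ ordered bases consisting of elements of $\cX$. The stabilizer of $U$ acts on $U$ through a finite subgroup of ${\rm GL}_{r}(\bbQ)$, and such a group has order at most $48$. The kernel of this action fixes an element of $\cX$, so its index in the Galois group is at least $d'$. Hence $U$ has at least $d'/48$ distinct conjugates. No two of them have a basis in common, so
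\[
(d'/48)(N_{r}/2)^{r}\le d'^{\,r}.
\]

It follows that $N_{3}\ll d'^{\,2/3}$. In a dependent quadruple, one entry lies in the span of the other three. So there are at most $4k^{3}sN_{3}$ such quadruples.
\end{proof}

\begin{lemma}
\label{lem:line}
Let $T$ be a subtorus of $\Gm^{4}$ of dimension $1$, and let $q\mid n$. The points $\xi_{\bi}^{q}$ which lie on $T$ are all conjugate. In particular, each is determined by any one of its coordinates.
\end{lemma}

\begin{proof}
Each of them generates the unique subgroup of $T$ of order $n/q$.
\end{proof}

\begin{lemma}
\label{lem:count}
Let $B$ be a torsion coset in $\Gm^{4}$ of dimension $j\in\{1,2,3\}$ with $q_{B}\mid n$. Let $b$ be the number of independent $\bi\in\cG^{4}$ for which $\xi_{\bi}$ lies on a conjugate of $B$. There are positive integers $e_{l}$, for $j+2\le l\le4$, such that
\begin{equation}
\label{eq:count1}
b\lesssim\frac{d^{j}k\Delta(B)}{n}\prod_{l=j+2}^{4}\frac{\psi(e_{l})}{e_{l}}.
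\end{equation}
If $j=1$, then also
\begin{equation}
\label{eq:count2}
b\lesssim\frac{d^{2}k\Delta(B)^{1/2}}{n}\,\psi(e_{4})
\qquad\text{and}\qquad
b\le k\,\psi(q_{B})\psi(e_{3})\psi(e_{4}).
\end{equation}
\end{lemma}

\begin{proof}
After a permutation of the coordinates, $\Lambda_{B}$ has a triangular basis $\la^{(j+1)},\ldots,\la^{(4)}$, in which the $l$-th entry $e_{l}$ of $\la^{(l)}$ is positive and all later entries are zero. The product of any entry of $\la^{(j+1)}$ with $e_{j+2}\cdots e_{4}$ is zero or a maximal minor. Hence
\[
|\la^{(j+1)}|\,e_{j+2}\cdots e_{4}\le\Delta(B).
\]
By Lemma~\ref{lem:relations}, there are $\lesssim d^{j}k|\la^{(j+1)}|/n$ choices for $(i_{1},\ldots,i_{j+1})$. For $l\ge j+2$, the relation $\la^{(l)}$ determines $\xi_{i_{l}}^{e_{l}}$ from the earlier entries, which leaves at most $\psi(e_{l})$ choices for $i_{l}$. This proves (\ref{eq:count1}).

Let $j=1$. The vectors $\la^{(2)}$ and $\la^{(3)}$ span a lattice in $\bbZ^{3}$ whose maximal minors are at most $\Delta(B)$ in absolute value. By Minkowski's theorem, it contains a non-zero $\la$ with $|\la|\ll\Delta(B)^{1/2}$. Using $\nu(\la)$ to count the triples $(i_{1},i_{2},i_{3})$, we obtain the first bound in (\ref{eq:count2}). For the second, note that $\xi_{\bi}^{q_{B}}$ lies on $T_{B}$. By Lemma~\ref{lem:line}, each $i_{1}$ leaves at most $\psi(q_{B})$ choices for $i_{2}$.
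\end{proof}

\section{Proof of Theorem~\ref{thm:one}}

Assume that $d^{20/7}\le n^{1-\eps}$. Define $x$ and $z$ by
\[
n=x^{20},\qquad k=x^{6}z.
\]
From our assumption, Lemma~\ref{lem:many} and $k\le d$, we have
\begin{equation}
\label{eq:sizes}
d\le x^{7},\qquad 1\le s^{2}\lesssim z\le xn^{-7\eps/20}.
\end{equation}

Let $\Pi$ be the set of independent quadruples in $\cG^{4}$. Since $sd^{2/3}/k\lesssim x^{-4/3}$, Lemma~\ref{lem:rank} shows that $|\Pi|\gg k^{4}$. We apply Lemma~\ref{lem:main} with $m=4$ and $q=t_{0}=1$. Here $C\lesssim k$, so
\[
\theta_{1}\lesssim\frac{d^{5/2}}{n}\le x^{-5/2},\qquad
\theta_{2}\lesssim\frac{d^{4}}{k^{2}n}\lesssim x^{-4},
\]
and, by Lemma~\ref{lem:many},
\[
\theta_{3}\lesssim\frac{d^{3}}{kn^{3/4}}\lesssim\frac{d^{5}}{n^{7/4}}\le n^{-7\eps/4}.
\]
The last estimate is the source of the exponent $20/7$. We obtain $t$, $j$ and the blocks $\Pi_{B}$ of a set $\Pi'$.

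Compare property (c) with (\ref{eq:count1}), recalling that $\psi(e_{l})\le e_{l}$. If $j=3$ we get $x^{13}z^{3}\lesssim x^{7}z$, and if $j=2$ we get $x^{2}z^{2}\lesssim z$. Both are false, so $j=1$. Property (c) now reads
\begin{equation}
\label{eq:block}
|\Pi_{B}|\gtrsim\Delta(B)\,zt^{3/4}x^{-9}.
\end{equation}
Since $dk/n\le zx^{-7}$, the same comparison shows that $e_{l}\lesssim x^{2}\psi(e_{l})$ for $l=3,4$. By (\ref{eq:fibre2}), $\psi(e_{l})\lesssim s+x^{-11}\psi(e_{l})$, and hence
\begin{equation}
\label{eq:small}
\psi(e_{3})\lesssim s,\qquad\psi(e_{4})\lesssim s.
\end{equation}

There are $\lesssim1$ possibilities for $q_{B}$ and for the dyadic ranges of $\Delta(T_{B})$ and $|\Pi_{B}|$. So, after discarding blocks, we may assume that $|\Pi'|\gtrsim k^{4}$ and that every block satisfies
\[
q_{B}=q,\qquad e\le\Delta(T_{B})<2e,\qquad b\le|\Pi_{B}|<2b,
\]
for some divisor $q$ of $n$ and some $e,b\ge1$. Then (\ref{eq:block}) becomes
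\begin{equation}
\label{eq:b}
b\gtrsim qezt^{3/4}x^{-9}.
\end{equation}

A subtorus $T$ of dimension $1$ is determined by the four maximal minors of $\Lambda_{T}$. So only $\ll e^{4}$ subtori occur as $T_{B}$. By Lemma~\ref{lem:line}, each of them contains $\xi_{\bi}^{q}$ for at most $k\psi(q)^{3}$ quadruples $\bi$. Therefore
\begin{equation}
\label{eq:e}
e\gtrsim\left(k/\psi(q)\right)^{3/4}.
\end{equation}

\subsection{The case $dq>ns_{q}$}

Put $y=dq/n$. Then $q\ge x^{13}y$, and $\psi(q)\lesssim y$ by (\ref{eq:fibre}). So (\ref{eq:e}) gives
\begin{equation}
\label{eq:lower}
qe\gtrsim x^{35/2}z^{3/4}y^{1/4}.
\end{equation}

On the other hand, (\ref{eq:count2}) and (\ref{eq:small}) give $b\lesssim zs(qe)^{1/2}$ and $b\lesssim x^{6}zys^{2}$. Combining each of these with (\ref{eq:b}) and $s^{2}\lesssim z$, we obtain
\[
qe\lesssim x^{18}z\qquad\text{and}\qquad qe\lesssim x^{15}zy.
\]
Their geometric mean, with weights $3/4$ and $1/4$, is $qe\lesssim x^{69/4}zy^{1/4}$. Together with (\ref{eq:lower}) this gives $x\lesssim z$, which contradicts (\ref{eq:sizes}).

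\subsection{The case $dq\le ns_{q}$}

Here we show that the blocks are large. The points $\xi_{\bi}^{q}$ then fall into few Galois orbits, and we can return to pairs.

By (\ref{eq:fibre}), $\psi(q)\lesssim s_{q}\le s\lesssim z$. So (\ref{eq:e}) gives $e\gtrsim x^{9/2}$, and (\ref{eq:b}) gives
\begin{equation}
\label{eq:first}
b/q\gtrsim zx^{-9/2}.
\end{equation}

We need a second lower bound for $b$. By Minkowski's theorem, each lattice $\Lambda_{T_{B}}$ contains a non-zero $\la$ with $|\la|\ll e^{1/3}$, and then $q\la\in\Lambda_{B}$. There are $\ll e^{4/3}$ vectors of this size in $\bbZ^{4}$. Summing the bound for $\nu(q\la)$ in Lemma~\ref{lem:relations} over all of them, we get
\[
x^{24}z^{4}=k^{4}\lesssim e^{4/3}\cdot x^{7}z\cdot qe^{1/3}.
\]
Eliminating $e$ by means of (\ref{eq:b}), we find that
\[
x^{2}z^{14/3}\lesssim b^{5/3}q^{-2/3}t^{-5/4}
=\left(qb^{3}\right)^{1/4}\left(\frac{b}{qt}\right)^{11/12}t^{-1/3}.
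\]
The conjugates of $B$ together contain at most $qn$ points of order dividing $n$, and hence $\lesssim q$ Galois orbits of points of order $n$. Since $\psi(1)=1$, property (b) shows that $b\lesssim qt$. Therefore
\begin{equation}
\label{eq:second}
qb^{3}\gtrsim x^{8}z^{56/3}\gtrsim x^{8}z^{8}.
\end{equation}

Now let $\Pi_{2}$ be the projection of $\Pi'$ onto the first two coordinates. It consists of $\gtrsim k^{2}$ independent pairs. By Lemma~\ref{lem:line}, each block projects onto at least $b/\psi(q)^{2}\gtrsim b/s_{q}^{2}$ pairs, and the points $(\xi_{i_{1}}^{q},\xi_{i_{2}}^{q})$ for these pairs lie in a single Galois orbit. So the number of orbits arising from $\Pi_{2}$ is
\[
\lesssim k^{2}s_{q}^{2}/b=(k/s_{q})^{2}/t_{0},\qquad\text{where}\quad t_{0}=b/s_{q}^{4}\gtrsim b/z^{2}.
\]

We apply Lemma~\ref{lem:pairs} to $\Pi_{2}$ with these values of $q$ and $t_{0}$. Using $d^{2}/n\le x^{-6}$ and $1/\ell\lesssim1$, and then (\ref{eq:first}) and (\ref{eq:second}), we have
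\[
\theta^{2}\lesssim\frac{q}{x^{6}t_{0}}+\frac{k^{2}}{x^{6}qt_{0}^{3}}
\lesssim\frac{qz^{2}}{x^{6}b}+\frac{x^{6}z^{8}}{qb^{3}}
\lesssim zx^{-3/2}+x^{-2}\lesssim x^{-1/2}.
\]
Thus $\theta\lesssim n^{-1/80}$ is negligible, contrary to Lemma~\ref{lem:pairs}. This completes the proof of Theorem~\ref{thm:one}.

\end{document}
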